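\documentclass[11pt,centertags]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem*{question*}{Question}
\theoremstyle{plain}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{corollary}[definition]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[definition]{Remark}

\renewcommand{\labelenumi}{(\roman{enumi})}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CP}{\mathbb{C}P}
\newcommand{\db}{\overline{\partial}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\M}{\mathfrak{M}}
\newcommand{\Mbar}{\overline{\mathfrak{M}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\id}{\mathrm{id}}
\newcommand{\step}[1]{\medskip\noindent\textbf{Step #1}\,}

\begin{document}

\title[Loss of arithmetic genus in Gromov limits]{Loss of arithmetic genus in Gromov limits of pseudoholomorphic curves}
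\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{53D45, 32Q65, 14H20}

\begin{abstract}
For every $g\ge4$ we construct embedded pseudoholomorphic curves of genus $g$ in $\CP^3$ that converge with multiplicity one to an algebraic curve of arithmetic genus less than $g$, while the almost complex structures converge in $C^\infty$ to the standard one. It follows that the question of Ruan and Tian on a refined Gromov compactification, as formulated by Zinger, has a negative answer in every genus $g\ge4$. For $g\ge6$ the examples can be made almost K\"ahler. There are also examples of arbitrarily large genus in which more than an eighth of the genus is lost. The proofs rest on a blow-up analysis of an inhomogeneous Cauchy--Riemann equation on the Milnor fibers of a plane curve singularity.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction and main results}

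Let $(X,\omega)$ be a closed symplectic manifold with an $\omega$-tame almost complex structure $J$. The space $\M_{g,k}(A;J)$ of $J$-holomorphic maps in the class $A\in H_2(X)$, defined on smooth Riemann surfaces of genus $g$ with $k$ marked points, lies in the compact space $\Mbar_{g,k}(A;J)$ of stable maps. For $g>0$ it is usually far from dense. Indeed, one can attach a constant component of positive genus, called a \emph{ghost}, to any curve of lower genus, and the result is rarely a limit of maps with smooth domain. Ruan and Tian \cite[p.\,276]{RT} raised the problem of finding a smaller compactification. Zinger \cite[Question 1]{ZQ} states it as follows.

\begin{question*}
``Is there a natural Hausdorff space $\Mbar{}^0_{g,k}(A;J)$ of $k$ marked $J$-holomorphic maps to $X$ with images of arithmetic genus at least $g$ containing $\M_{g,k}(A;J)$ as an open subspace so that $\Mbar{}^0_{g,k}(A;J)$ is compact whenever $X$ is?''
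\end{question*}

Naturality includes compatibility with inclusions of almost complex submanifolds. The condition on the image reflects a basic fact of algebraic geometry. Suppose that smooth curves of genus $g$ in $\CP^n$ converge with multiplicity one to a reduced curve $C$. A limit $Z$ in the Hilbert scheme differs from $C$ only by embedded points. Hence $1-g=\chi(\cO_Z)\ge\chi(\cO_C)$, and the arithmetic genus $p_a(C)=1-\chi(\cO_C)$ satisfies
\begin{equation}\label{eq:semi}
p_a(C)\ge g .
\end{equation}

In genus zero the space of stable maps answers the question. Zinger \cite{Z1} gave a positive answer in genus one, and Niu \cite{Niu} treated genus two. In higher genus, necessary conditions for a ghost to occur in a limit of smooth pseudoholomorphic curves were found by Doan and Walpuski \cite{DW} and by Ekholm and Shende \cite{ES}. For algebraic targets, Rezaee and Swaminathan \cite{RS1,RS2} obtained sufficient conditions as well as further obstructions. More recently, Xu \cite{Xu} defined reduced Gromov--Witten invariants in all genera without using a refined compactification, and Zhang \cite{Zh} bounded the genus of a simple curve quadratically in terms of its area.

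We show that for every $g\ge4$ inequality (\ref{eq:semi}) is destroyed by perturbations of the complex structure that tend to zero in $C^\infty$. Consequently the answer to the question is negative in these genera.

\smallskip

By a \emph{curve} in a complex manifold we mean a compact, connected, reduced analytic subset of dimension one. If its normalization has components of genera $g_1,\dots,g_e$, then
\begin{equation}\label{eq:pa}
p_a(C)=\sum_{i=1}^e g_i-e+1+\sum_{p\in C}\delta(C,p),
\end{equation}
where $\delta(C,p)$ is the codimension of the local ring $\cO_{C,p}$ in its normalization. The standard complex structure of $\C^n$ or $\CP^n$ is denoted by $J_0$.

\begin{definition}[Convergence with multiplicity one]
Let $C$ be a curve with exactly one singular point $p$. Closed, connected, oriented, embedded surfaces $\Sigma_\nu$ \emph{converge} to $C$ if the following holds: they are homologous to $C$, they tend to $C$ in Hausdorff distance, and on compact subsets of the complement of $p$ the convergence is one-sheeted and $C^\infty$.
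\end{definition}

\begin{theorem}[Loss of genus]\label{thm:loss}
Let $n\ge3$ and $g\ge4$. There exist a curve $C\subset\CP^n$ with one singular point, almost complex structures $J_\nu\to J_0$ in $C^\infty$, and embedded $J_\nu$-holomorphic curves $\Sigma_\nu$ of genus $g$ converging to $C$, such that
\[
p_a(C)<g .
\]
If $g\ge6$, all $J_\nu$ can be chosen compatible with a single K\"ahler form on $(\CP^n,J_0)$.
\end{theorem}

In all cases $J_\nu$ is tamed by the Fubini--Study form once $\nu$ is large. The loss also occurs for a fixed almost complex structure.

\begin{theorem}[Fixed almost complex structure]\label{thm:fixed}
Let $g\ge4$. There is a curve $C\subset\CP^3$ with one singular point and $p_a(C)<g$ that has the following two properties.
\begin{enumerate}
\item Arbitrarily $C^\infty$-close to $J_0$ there is an almost complex structure $J$ on $\CP^3$, equal to $J_0$ to infinite order along $C$, such that embedded $J$-holomorphic curves of genus $g$ converge to $C$.
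\item There is a tame almost complex structure $J$ on $\CP^3\times\CP^1$, having $(\CP^3\times\{0\},J_0)$ as an almost complex submanifold, such that embedded $J$-holomorphic curves of genus $g$ converge to $C\times\{0\}$. If $g\ge6$, then $J$ can be chosen compatible with a symplectic form.
\end{enumerate}
\end{theorem}

Part (ii) allows us to answer the question without having to define the arithmetic genus for a nonintegrable structure.

\begin{corollary}[The question of Ruan and Tian]\label{cor:RT}
Let $g\ge4$ and $k\ge0$. It is impossible to assign to every closed tame almost complex manifold $(X,J)$ and every $A\in H_2(X)$ a topological space $\Mbar{}^0_{g,k}(A;J)$ of $k$-marked $J$-holomorphic maps in the class $A$, with possibly singular compact domains, in such a way that the following conditions hold.
\begin{description}
\item[(Compactness)] The space is compact and contains $\M_{g,k}(A;J)$, and the images of its elements vary continuously in Hausdorff distance.
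\item[(Naturality)] An element whose image lies in a closed almost complex submanifold $Y\subset X$ belongs to one of the spaces assigned to $(Y,J|_Y)$.
\item[(Genus)] If $(X,J)=(\CP^3,J_0)$ and the image of an element is a curve $C$ with $[C]=A$, then $p_a(C)\ge g$.
\end{description}
For $g\ge6$ this remains impossible when only almost K\"ahler manifolds are considered.
\end{corollary}

Nor can (\ref{eq:semi}) be repaired by allowing an error of size $o(g)$.

\begin{theorem}[Proportional loss]\label{thm:prop}
For every integer $k\ge1$ there is a rational curve $C\subset\CP^3$ with one singular point and $p_a(C)\le 7k^2-2k$ that is the limit of embedded $J_\nu$-holomorphic curves of genus $8k^2-2k$, where $J_\nu\to J_0$ in $C^\infty$.
\end{theorem}

\begin{remark}
We do not decide the question in genus three, and we do not know whether the examples of genus four and five can be made almost K\"ahler. Our almost complex structures are not generic. Nothing here prevents reduced invariants from being defined by other means, as in \cite{Xu}.
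\end{remark}

The mechanism is local. Let $f(x,y)$ define a plane curve singularity, and consider the equation $\db v=\bar x\,d\bar y$ on the nearby fibers $\{f=\eps\}$. If the singularity is bad enough, then every solution becomes large along a suitable sequence $\eps\to0$. After division by their size, suitably normalized solutions converge to a function $w$ on $\{f=0\}$ that is holomorphic on each branch but does not extend holomorphically to $\C^2$. The graph of $w$ therefore has smaller $\delta$-invariant than $\{f=0\}$. The graphs converging to it have the full genus of the Milnor fiber, and they are pseudoholomorphic for almost complex structures that tend to $J_0$.

Section \ref{sec:dbar} carries out this analysis. Section \ref{sec:models} turns it into local models in $\C^3$ and gives a separate, explicit construction for the almost K\"ahler case. In Section \ref{sec:closed} we insert the models into projective curves and prove the results stated above.

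\section{A Cauchy--Riemann equation on Milnor fibers}\label{sec:dbar}

Here we produce the function $w$. Let $f\in\C[x,y]$ be monic of degree $m$ in $y$, with $f(0,y)=y^m$ and with an isolated critical point at the origin. Put
\[
C_\eps(\rho)=\{(x,y)\in\C^2 : f(x,y)=\eps,\ |x|\le\rho\}.
\]
Fix $r>0$ such that $f(x,\cdot)$ has $m$ distinct roots for $0<|x|\le4r$. Over any closed annulus in this range, and for small $\eps$, the curves $\{f=\eps\}$ and $\{f=0\}$ are unramified $m$-sheeted covers. We identify them by matching nearest sheets. This identification is biholomorphic and preserves $x$.

Let $\ell$ be the number of branches of $\{f=0\}$ at the origin and let $\delta(f)$ be its $\delta$-invariant. For fixed $\rho\le4r$ and small $\eps\ne0$, the surface $C_\eps(\rho)$ is the Milnor fiber of $f$ with collars attached. By Milnor \cite[Thms.\,6.5, 7.2 and 10.5]{Mi}, it is connected, it has $\ell$ boundary circles, and its first Betti number is $2\delta(f)-\ell+1$. Thus
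\begin{equation}\label{eq:milnor}
\text{$C_\eps(\rho)$ is connected of genus }\delta(f)-\ell+1 .
\end{equation}

Fix a holomorphic polynomial $1$-form $\beta$ on $\C^2$. Write $d\beta=q\,dx\wedge dy$, and let $\alpha=\bar\beta$, which is a form of type $(0,1)$. Our hypothesis is that for every neighborhood $U$ of the origin,
\begin{equation}\label{eq:vol}
\limsup_{s\to0}\ \frac1s\int_{U\cap\{|f|<s\}}|q|^2\,dV=\infty .
\end{equation}
Lebesgue measure is denoted by $dV$ on $\C^2$ and by $dA$ on $\C$. The letter $K$ stands for constants independent of $\eps$.

\begin{theorem}[Nonextendable limits]\label{thm:local}
Assume (\ref{eq:vol}). There are nonzero numbers $\eps_\nu\to0$, positive numbers $c_\nu\to0$, smooth functions $w_\nu$ on $C_{\eps_\nu}(r)$ satisfying
\[
\db w_\nu=c_\nu\,\alpha ,
\]
and a continuous function $w$ on $C_0(r)$, holomorphic away from the origin and with $w(0)=0$, such that the following holds.
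\begin{enumerate}
\item $w_\nu\to w$ in $C^\infty$ over every annulus $0<\rho\le|x|\le r$.
\item $\lim_{\rho\to0}\limsup_{\nu\to\infty}\sup_{C_{\eps_\nu}(\rho)}|w_\nu|=0$.
\item The germ of $w$ at the origin is not the restriction of a holomorphic germ on $\C^2$.
\end{enumerate}
If a finite group of diagonal unitary matrices preserves $f$ and multiplies $\alpha$ by a character, then $w$ can be chosen so that it is multiplied by the same character.
\end{theorem}

\subsection{Blow-up of solutions}

The first lemma uses the classical observation that a positive measure with bounded Cauchy transform has linear growth.

\begin{lemma}\label{lem:blowup}
Assume (\ref{eq:vol}). For each small $\eps\neq0$ let $v_\eps$ be any smooth solution of $\db v_\eps=\alpha$ on $C_\eps(r)$, and put $M_\eps=\sup_{C_\eps(r)}|v_\eps|$. Then $\limsup_{\eps\to0}M_\eps=\infty$.
\end{lemma}

\begin{proof}
Choose a smooth function $\chi\ge0$ that equals $1$ near the origin and whose support is a compact subset of $\{|x|<r\}$ containing no other critical point of $f$. Let $\sigma_\eps$ be the holomorphic $1$-form on $\{f=\eps\}$ determined by $df\wedge\sigma_\eps=dx\wedge dy$. Since $q\sigma_\eps$ is holomorphic, Stokes' theorem gives
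\[
I(\eps):=\int_{\{f=\eps\}}\chi\,\alpha\wedge q\sigma_\eps=\int_{\{f=\eps\}}\chi\,dv_\eps\wedge q\sigma_\eps=-\int_{\{f=\eps\}}v_\eps\,d\chi\wedge q\sigma_\eps .
\]
The map $f$ is a submersion on the support of $d\chi$, so $|I(\eps)|\le KM_\eps$.

For a compactly supported smooth $(0,1)$-form $\psi$ and a regular value $\eps$ we have the residue formula
\[
\int_{\C^2}\frac{d(\psi\wedge dx\wedge dy)}{f-\eps}=\pm2\pi i\int_{\{f=\eps\}}\psi\wedge\sigma_\eps .
\]
After a partition of unity, this is the Cauchy--Pompeiu formula in coordinates of which $f$ is the first. Apply it to $\psi=\chi q\alpha$. Since $d\alpha\wedge q\,dx\wedge dy=4|q|^2dV$, we obtain
\begin{equation}\label{eq:res}
4\int\frac{\chi|q|^2}{f-\eps}\,dV+\int\frac{d\chi\wedge\alpha\wedge q\,dx\wedge dy}{f-\eps}=\pm2\pi i\,I(\eps).
\end{equation}
The second integral is bounded uniformly in $\eps$, again because $f$ is a submersion on the support of $d\chi$.

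Let $\mu$ be the push-forward of the measure $\chi|q|^2dV$ under $f$. It is a positive measure with smooth density away from $0$. The first integral in (\ref{eq:res}) is its Cauchy transform $G(\eps)=\int(\zeta-\eps)^{-1}d\mu(\zeta)$, and we have shown that $|G(\eps)|\le K(M_\eps+1)$. If $M_\eps$ were bounded near $0$, then Fubini's theorem would give
\[
\mu\bigl(\{|\zeta|<s\}\bigr)=-\frac1{2\pi i}\oint_{|\eps|=s}G(\eps)\,d\eps\le Ks
\]
for all small $s$. This contradicts (\ref{eq:vol}).
\end{proof}

\subsection{A maximum principle}

In a local holomorphic coordinate $z$ on $\{f=\eps\}$ we have $\alpha=\bar a\,d\bar z$ with $a$ holomorphic. Every solution of $\db w=c\alpha$ is therefore harmonic. We also need the following refinement, which holds uniformly as the fiber degenerates.

\begin{lemma}\label{lem:sub}
Let $\varphi\colon\C\to\R$ be smooth, with $\varphi_{\zeta\bar\zeta}\ge\eta>0$. There is $c_0>0$, independent of small $\eps\ne0$, with the following property. If $0\le c\le c_0$, and $w$ satisfies $\db w=c\alpha$ and $|w|\le1$ on $C_\eps(r)$, then
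\[
\varphi(w)+\eta\,(|x|^2+|y|^2)
\]
is subharmonic.
\end{lemma}

\begin{proof}
Put $E^2=|x_z|^2+|y_z|^2$. The surfaces $C_\eps(r)$ lie in a fixed bounded set, so $|w_{\bar z}|\le KcE$. Since $w_{z\bar z}=0$,
\begin{align*}
(\varphi\circ w)_{z\bar z}&=\varphi_{\zeta\bar\zeta}\,(|w_z|^2+|w_{\bar z}|^2)+2\operatorname{Re}(\varphi_{\zeta\zeta}\,w_zw_{\bar z})\\
&\ge\eta|w_z|^2-2K'cE|w_z|\ \ge\ -\frac{(K'c)^2}{\eta}E^2 ,
\end{align*}
where $K'>0$ depends on $\varphi$ but not on $\eps$. As $(|x|^2+|y|^2)_{z\bar z}=E^2$, we may take $c_0=\eta/K'$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:local}}

There are three steps.

\step{1} We normalize the solutions. For small $\eps\neq0$ the curve $\{f=\eps\}$ is smooth and has no compact component. Hence it carries a smooth solution of $\db v=\alpha$, see \cite[Thm.\,25.6]{Fo}. Over the annulus $r\le|x|\le3r$, Lagrange interpolation gives unique expansions
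\[
v=\sum_{j=0}^{m-1}v^j(x)\,y^j,\qquad \alpha=\sum_{j=0}^{m-1}\alpha^j(x)\,y^j\,d\bar x .
\]
The superscripts on $v$ and $\alpha$ are indices. We have $\partial v^j/\partial\bar x=\alpha^j$ and $|\alpha^j|\le K$. Moreover $|v^j(x)|$ is at most $K$ times the largest value of $|v|$ over $x$.

For $|x|<3r$ put
\[
H^j(x)=\frac1{2\pi i}\oint_{|\zeta|=3r}\frac{v^j(\zeta)}{\zeta-x}\,d\zeta ,
\]
and replace $v$ by the solution $v-\sum_jH^j(x)y^j$. The Cauchy integral of $H^j$ over $|\zeta|=r$ vanishes for $|x|>r$. By the Cauchy--Pompeiu formula, the new solution therefore satisfies
\begin{equation}\label{eq:norm}
v^j(x)=-\frac1{2\pi i}\oint_{|\zeta|=r}\frac{v^j(\zeta)}{\zeta-x}\,d\zeta-\frac1\pi\int_{r<|\zeta|<3r}\frac{\alpha^j(\zeta)}{\zeta-x}\,dA(\zeta)
\end{equation}
for $r<|x|<3r$.

For each $\eps$ choose a solution $v_\eps$ over $|x|<3r$ that satisfies (\ref{eq:norm}). This condition is affine and is compatible with rotations of $x$ and $y$. If a symmetry group is given, we may thus average and assume that $v_\eps$ transforms like $\alpha$.

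By the maximum principle, $M_\eps=\sup_{C_\eps(r)}|v_\eps|$ is attained over $|x|=r$. Applying (\ref{eq:norm}) over $|x|=2r$, and then the maximum principle again, we get
\begin{equation}\label{eq:double}
\sup_{C_\eps(2r)}|v_\eps|\le K(M_\eps+1).
\end{equation}

\step{2} We pass to the limit. By Lemma \ref{lem:blowup} there are $\eps_\nu\to0$ with $M_{\eps_\nu}\to\infty$. Set $c_\nu=1/M_{\eps_\nu}$ and $w_\nu=c_\nu v_{\eps_\nu}$. These functions are harmonic, and by (\ref{eq:double}) they are uniformly bounded over $|x|\le2r$. A subsequence converges in $C^\infty$ over compact subsets of $0<|x|<2r$ to a bounded function $w$, which is holomorphic because $c_\nu\to0$. It inherits the symmetry, and it is not zero, since its maximum modulus over $|x|=r$ is $1$.

Expand $w=\sum_{j<m}w^j(x)y^j$, with $w^j$ holomorphic on $0<|x|<2r$. Multiplying (\ref{eq:norm}) by $c_\nu$ and taking the limit gives
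\[
w^j(x)=-\frac1{2\pi i}\oint_{|\zeta|=r}\frac{w^j(\zeta)}{\zeta-x}\,d\zeta,\qquad r<|x|<2r .
\]
Suppose that the germ of $w$ extended holomorphically to $\C^2$. Weierstrass division by $f$ would then show that each $w^j$ is holomorphic at $x=0$. The integrals above would vanish, so $w$ would be zero. Hence the germ of $w$ does not extend.

\step{3} We control the functions near the singular point. Being bounded, $w$ has a limit at the origin along each branch. Let $\Lambda\subset\C$ be the finite set of these limits and put $P(\zeta)=\prod_{\lambda\in\Lambda}(\zeta-\lambda)$. For $\eta>0$ apply Lemma \ref{lem:sub} to $\varphi=|P|^2+\eta|\zeta|^2$. For large $\nu$ it yields
\[
\sup_{C_{\eps_\nu}(\rho)}|P(w_\nu)|^2\le\sup_{\partial C_{\eps_\nu}(\rho)}|P(w_\nu)|^2+K\eta ,
\]
with $K$ independent of $\eta$. Let first $\nu\to\infty$, then $\eta\to0$, and finally $\rho\to0$. We find that
\[
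\lim_{\rho\to0}\ \limsup_{\nu\to\infty}\ \sup_{C_{\eps_\nu}(\rho)}|P(w_\nu)|=0 .
\]

Take arbitrarily small disjoint disks around the points of $\Lambda$. If $\rho$ is small and $\nu$ is large, then $w_\nu$ maps $C_{\eps_\nu}(\rho)$ into their union, and its boundary values meet every one of them. Since $C_{\eps_\nu}(\rho)$ is connected, $\Lambda$ is a single point $\lambda$. If the character is nontrivial, then $\lambda=0$. Subtracting $\lambda$ from $w_\nu$ and $w$ gives all assertions of the theorem. \qed

\section{Local models}\label{sec:models}

We next construct degenerating pseudoholomorphic curves in $\C^3$. The first coordinate is still called $x$, and $D_r=\{|x|<r\}$.

\begin{definition}[Local models]\label{def:model}
A \emph{local model of genus $h$} consists of the following data on $D_r\times\C^2$.
\begin{description}
\item[(M1)] A reduced one-dimensional analytic subset $\Gamma$ that is proper over $D_r$, meets $\{x=0\}$ only at the origin, and is an unramified cover over $D_r\setminus\{0\}$.
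\item[(M2)] Almost complex structures $I_\nu$ converging to $J_0$ in $C^\infty$ on compact sets.
\item[(M3)] Embedded $I_\nu$-holomorphic curves $\Gamma_\nu$, proper over $D_r$, that converge to $\Gamma$ in Hausdorff distance over each $\overline D_\rho$, $\rho<r$. Over each closed annulus in $D_r\setminus\{0\}$ and for large $\nu$, the curve $\Gamma_\nu$ is the image of $\Gamma$ under a map $z\mapsto z+(0,e_\nu(z))$, where $e_\nu\to0$ in $C^\infty$.
\end{description}
We require that for $0<\rho<r$ and large $\nu$ the part of $\Gamma_\nu$ over $\overline D_\rho$ be connected of genus $h$. If $\Gamma$ has $\ell$ branches, the \emph{excess} of the model is
\[
h+\ell-1-\delta(\Gamma,0).
\]
The model is \emph{compatible} if each $I_\nu$ is compatible with the standard symplectic form.
\end{definition}

\subsection{The graph construction}

Solutions of an inhomogeneous Cauchy--Riemann equation become pseudoholomorphic curves by a construction of Gromov \cite{Gr}; for a version with a connection form see \cite[Sec.\,3.1]{Ott}. Given a $(0,1)$-form $\alpha$ on $\C^2$, define an endomorphism of $T(\C^2\times\C)$ by
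\[
I_\alpha(\xi,\zeta)=\bigl(i\xi,\ i\zeta-2i\,\alpha(\xi)\bigr).
\]
Since $\alpha(i\xi)=-i\alpha(\xi)$, we have $I_\alpha^2=-1$. A function $v$ on a smooth complex curve in $\C^2$ satisfies $dv(i\xi)=i\,dv(\xi)-2i\,\db v(\xi)$. Its graph is thus $I_\alpha$-holomorphic precisely when $\db v=\alpha$.

\begin{lemma}\label{lem:graph}
In the situation of Theorem \ref{thm:local}, let $\Gamma$ and $\Gamma_\nu$ be the graphs of $w$ and $w_\nu$ over $|x|<r$, and let $I_\nu=I_{c_\nu\alpha}$. These data form a local model of genus $\delta(f)-\ell+1$ with $\ell$ branches. Its excess is $\delta(f)-\delta(\Gamma,0)\ge1$.
\end{lemma}

\begin{proof}
The function $w$ is holomorphic on the normalization of $\{f=0\}$ near the origin. So $\Gamma$ satisfies (M1) and has the same normalization. Condition (M2) holds because $c_\nu\to0$, and (M3) follows from Theorem \ref{thm:local}\,(i) and (ii). The genus is given by (\ref{eq:milnor}). The local ring of $\Gamma$ contains that of $\{f=0\}$ together with $w$, and so it is strictly larger by Theorem \ref{thm:local}\,(iii).
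\end{proof}

\subsection{Examples}

\begin{proposition}\label{prop:four}
There is a local model of genus $4$ with three branches and positive excess.
\end{proposition}

\begin{proof}
Take
\[
f=(y^2-x^2)(y^2-x^3),\qquad \beta=x\,dy,\qquad q=1 .
\]
The zero set of $f$ consists of two lines and a cusp. The cusp has $\delta$-invariant $1$, the lines meet each other with multiplicity $1$, and each meets the cusp with multiplicity $2$. Hence $\ell=3$ and $\delta(f)=6$, and the Milnor fiber has genus $4$.

For small $s$ consider the set
\[
s^{1/4}\le|x|\le(s/4)^{1/5},\qquad |y|<\frac{\sqrt s}{2|x|}.
\]
It shrinks to the origin as $s\to0$. On it we have $|y|\le|x|$, and therefore $|f|\le2|x|^2(|y|^2+|x|^3)<s$. Its volume is
\[
\frac{\pi^2s}{2}\,\log\frac{(s/4)^{1/5}}{s^{1/4}}=\frac{\pi^2}{40}\,s\log\frac1s+O(s).
\]
So (\ref{eq:vol}) holds, and Lemma \ref{lem:graph} applies.
\end{proof}

\begin{proposition}\label{prop:large}
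For every $k\ge1$ there is a local model of genus $8k^2-2k$ with one branch and excess at least $k^2$.
\end{proposition}

\begin{proof}
Let $a=4k$ and $b=4k+1$, and take
\[
f=y^a-x^b,\qquad\beta=x^ky^{k-1}dy,\qquad q=kx^{k-1}y^{k-1}.
\]
The curve $\{f=0\}$ is parametrized by $(t^a,t^b)$. Its local ring is $\cO=\C\{t^a,t^b\}$, and $\delta(f)=(a-1)(b-1)/2=8k^2-2k$. The set $\{|f|<s\}$ contains the polydisk given by $|x|^b<s/2$ and $|y|^a<s/2$. The integral of $|q|^2$ over this polydisk is a positive multiple of $s^{2k/a+2k/b}$. The exponent is less than $1$, so (\ref{eq:vol}) holds.

An $ab$-th root of unity $\zeta$ acts by $(x,y)\mapsto(\zeta^ax,\zeta^by)$. It preserves $f$ and multiplies $\alpha$ by $\zeta^{-k(a+b)}$. We may thus choose $w$ in Theorem \ref{thm:local} of the form
\[
w=\sum_{j\ge0}\lambda_j\,t^{\gamma+jab},\qquad \gamma=ab-k(a+b)\in(0,ab).
\]
The ring $\cO$ contains every series of order at least $(a-1)(b-1)$. Since $w\notin\cO$, it follows that $\lambda_0\ne0$ and that $t^\gamma$ belongs to the local ring of $\Gamma$. This ring then contains the $k^2$ distinct monomials
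\[
t^{ab-ia-jb},\qquad 1\le i,j\le k .
\]
None of their exponents lies in the semigroup generated by $a$ and $b$, because $ab=i'a+j'b$ has no solution in positive integers. Hence $\delta(f)-\delta(\Gamma,0)\ge k^2$.
\end{proof}

\subsection{An almost K\"ahler model}

The structures $I_{c\alpha}$ are not compatible with the standard symplectic form. To obtain compatible ones we replace the inhomogeneous equation by a Beltrami equation, which we solve on a fixed Riemann surface.

\begin{proposition}\label{prop:kahler}
There is a compatible local model of genus $6$ with one branch and excess $1$.
\end{proposition}

\begin{proof}
Let $F=\{y^4=x^5+1\}$. Adding one point $\infty$ gives a compact Riemann surface $\overline F$ of genus $6$. Near $\infty$ there is a function $t$ such that $1/t$ is a coordinate and
\[
x=t^4,\qquad y=t^5(1+t^{-20})^{1/4}.
\]
Put $\varrho=\max\{1,|x|^{1/4}\}$. The line bundle $L=\cO(11\infty)$ has degree greater than $10$, so $H^1(\overline F,L)=0$. Hence $\db\colon W^{1,3}(L)\to L^3(\Lambda^{0,1}\otimes L)$ has a bounded right inverse. By the Sobolev embedding theorem this gives a bounded operator
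\[
T\colon L^\infty(\Lambda^{0,1}\otimes L)\to C^0(L),\qquad\db\circ T=\id .
\]
We regard $C^0(L)$ as the space of continuous functions $Q$ on $F$ for which $t^{-11}Q$ has a limit at $\infty$, with the norm $\|Q\|=\sup\varrho^{-11}|Q|$. In a smooth metric on $\overline F$ we have $|dx|\le K\varrho^5$. Thus, for measurable functions $\phi$ on $F$,
\begin{equation}\label{eq:T}
\|T(\phi\,d\bar x)\|\le K\sup\varrho^{-6}|\phi| .
\end{equation}

\step{1} Let $W=-T(\bar y\,d\bar x)$ and $\lambda=\lim_{t\to\infty}t^{-11}W$. We claim that $\lambda\ne0$.

The form $\sigma=dx/y^3$ is holomorphic on $F$ and equals $4t^{-12}(1+o(1))\,dt$ near $\infty$. We have $\bar y/y^3=|1+x^5|^{1/2}/(1+x^5)$, and $x\colon F\to\C$ has degree $4$. Applying Stokes' theorem to $W\sigma$ gives
\[
8\pi i\,\lambda=-\int_F\bar y\,d\bar x\wedge\sigma=-8i\int_\C\frac{|1+x^5|^{1/2}}{1+x^5}\,dA(x).
\]
Let $\varphi(s)=|1+s|^{1/2}$. The substitution $s=x^5$ turns the last integral, which converges absolutely, into
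\[
\frac45\int_\C\frac{\partial\varphi}{\partial s}\,|s|^{-8/5}\,dA(s)=\frac{32}{25}\int_0^\infty R^{-13/5}\int_{|s|<R}\frac{\partial\varphi}{\partial s}\,dA\ dR .
\]
Now $\varphi(Re^{i\theta})$ is a strictly increasing function of $\cos\theta$. By Green's formula,
\[
\int_{|s|<R}\frac{\partial\varphi}{\partial s}\,dA=\frac R2\int_0^{2\pi}\varphi(Re^{i\theta})\cos\theta\,d\theta>0 .
\]
This proves the claim.

\step{2} For small $\tau>0$ put $\kappa=\tau^6$ and $\Omega=\{\varrho<1/\tau\}\subset F$. We solve
\begin{equation}\label{eq:belt}
\db v=\kappa\,\bar x\,\db\bar v\qquad\text{on }\Omega .
\end{equation}
On $\Omega$ we have $|\kappa x|<\tau^2$. For $Q\in C^0(L)$ the equation
\begin{equation}\label{eq:vQ}
v-\kappa\,\bar x\,\bar v=y+\kappa Q
\end{equation}
therefore determines a function $v=v[Q]$ on $\Omega$, depending on $Q$ in a real affine way. Since $\kappa\varrho^5\le\tau$ on $\Omega$, it satisfies
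\[
\varrho^{-6}\,|v[0]-y|\le K\tau,\qquad \varrho^{-6}\,|v[Q]-v[0]|\le K\tau\|Q\| ,
\]
with $K$ independent of $\tau$. Outside $\Omega$ we have $\varrho^{-6}|y|\le K\tau$. By (\ref{eq:T}), the affine map
\[
Q\longmapsto-T\bigl(\mathbf 1_\Omega\,\overline{v[Q]}\,d\bar x\bigr)
\]
has linear part of norm $O(\tau)$ and sends $0$ to $W+O(\tau)$. For small $\tau$ it has a fixed point $Q_\tau$, and
\begin{equation}\label{eq:QW}
\|Q_\tau-W\|\le K\tau .
\end{equation}
Let $v=v[Q_\tau]$. Then $\db Q_\tau=-\bar v\,d\bar x$ on $\Omega$, so $Q_\tau$ and $v$ are smooth there by elliptic regularity. Applying $\db$ to (\ref{eq:vQ}) gives (\ref{eq:belt}).

\step{3} We rescale. Use coordinates $(X,Y,Z)$ on $D_1\times\C^2$, and let $\Gamma_\tau$ be the image of $\Omega$ under $(\tau^4x,\tau^5y,\tau^5v)$. It is a graph over the smooth curve $\{Y^4-X^5=\tau^{20},\ |X|<1\}$. In particular it is embedded, and by (\ref{eq:milnor}) its part over $\overline D_\rho$ is connected of genus $6$ for small $\tau$. Equation (\ref{eq:belt}) becomes
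\begin{equation}\label{eq:belt2}
\db Z=\tau^2\,\bar X\,\db\bar Z .
\end{equation}
Hence $\Gamma_\tau$ is holomorphic for the almost complex structure $I_\tau$ whose $(1,0)$-forms are spanned by $dX$, $dY$ and $dZ-\tau^2\bar X\,d\bar Z$. At each point, $I_\tau$ is the direct sum of the standard structure on $\C^2$ and a positively oriented complex structure on the $Z$-plane. It is therefore compatible with the standard symplectic form. Clearly $I_\tau\to J_0$ in $C^\infty$ as $\tau\to0$.

By (\ref{eq:vQ}) and (\ref{eq:QW}), we have $Z=Y+\tau^{11}W+O(\tau)$ uniformly on $\Omega$. Here $|\tau^{11}W|\le K(\tau\varrho)^{11}$, and over annuli in $D_1\setminus\{0\}$ we have $\tau^{11}W=\lambda s^{11}+o(1)$, where $s=\tau t$. Thus $\Gamma_\tau$ converges in Hausdorff distance to
\[
\Gamma=\{(s^4,\ s^5,\ s^5+\lambda s^{11}) : |s|<1\}.
\]
Over annuli the convergence is $C^\infty$, by interior estimates for the linear elliptic equation (\ref{eq:belt2}). Since $\lambda\neq0$, the local ring of $\Gamma$ is $\C\{s^4,s^5,s^{11}\}$. The exponents missing from it are $1,2,3,6,7$. So $\delta(\Gamma,0)=5$, and the excess is $1$.
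\end{proof}

\section{Closed curves}\label{sec:closed}

It remains to pass from local models to projective space. We first find algebraic curves with the required singularity, and then replace a neighborhood of the singular point by the model.

\subsection{Projective curves with a prescribed singularity}

The following lemma is standard. We include the proof because we need the normalization of the chart.

\begin{lemma}\label{lem:real}
Let $\Gamma\subset\C^3$ satisfy (M1) and be singular at the origin, with $\ell$ branches. Let $g_1,\dots,g_\ell\ge0$. There is a curve $C\subset\CP^3$ whose normalization has components of genera $g_1,\dots,g_\ell$ and whose only singular point is the origin $p$ of the affine chart $\C^3$. Moreover, the germ of $C$ at $p$ is $\Psi(\Gamma)$ for a biholomorphic germ $\Psi(z)=z+O(|z|^2)$.
\end{lemma}

\begin{proof}
Let $S$ be a disjoint union of compact Riemann surfaces of genera $g_i$, with a point $o_i$ on each. Identify the germ of $S$ at $\{o_1,\dots,o_\ell\}$ with the normalization of $(\Gamma,0)$, and let $\phi$ be the resulting germ of a map to $\C^3$. Let $\mathfrak m$ be the maximal ideal of $\cO_{\Gamma,0}$. Since $\mathfrak m^2$ contains $x^2$ times the conductor, there is an integer $N$ such that every germ vanishing to order $N$ at all $o_i$ lies in $\mathfrak m^2$. Any map that differs from $\phi$ by such germs is thus of the form $\Psi\circ\phi$ with $\Psi(z)=z+O(|z|^2)$.

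Put $D=N\sum_i o_i$. Take a line bundle $L$ on $S$ of large degree on each component, trivialized near the points $o_i$. The quadruples $s=(s_0,\dots,s_3)$ of sections of $L$ that agree with $(1,\phi)$ along $D$ form a nonempty affine space modeled on $H^0(L(-D))^4$. The sections of $L(-D)$ separate points and tangent vectors. For distinct $z,z'\in S\setminus\{o_1,\dots,o_\ell\}$, each of the following conditions on $s$ therefore has complex codimension $3$:
\[
s_1(z)=s_2(z)=s_3(z)=0,\qquad s(z)\wedge s(z')=0,\qquad s(z)\wedge ds(z)=0 .
\]
The points involved depend on at most two complex parameters, so a generic $s$ satisfies none of these conditions. It defines a map $S\to\CP^3$ that, away from the points $o_i$, is an injective immersion avoiding $p$. Its image is the required curve.
\end{proof}

\subsection{Inserting a local model}

Almost complex structures near $J_0$ can be written uniquely as
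\[
J(B)=(1+B)J_0(1+B)^{-1},\qquad BJ_0=-J_0B ,
\]
with $B$ small. If $\omega$ is a K\"ahler form for $J_0$, then $J(B)$ is $\omega$-compatible exactly when $B$ is symmetric for the K\"ahler metric. We cut off and interpolate almost complex structures by performing these operations on $B$. This preserves compatibility.

\begin{proposition}\label{prop:glue}
Let $(\Gamma,I_\nu,\Gamma_\nu)$ be a local model of excess $\Delta$. Let $C\subset\CP^n$, $n\ge3$, be a curve with one singular point $p$, and assume that a holomorphic chart at $p$ identifies the germ of $C$ with that of $\Gamma\times\{0\}\subset\C^3\times\C^{n-3}$. Let $U$ be a neighborhood of $p$. Then there are almost complex structures $J_\nu\to J_0$ in $C^\infty$ and embedded $J_\nu$-holomorphic curves $\Sigma_\nu$ such that the following holds.
\begin{enumerate}
\item $\Sigma_\nu$ has genus $p_a(C)+\Delta$ and converges to $C$.
\item Outside $U$ we have $J_\nu=J_0$ and $\Sigma_\nu=C$.
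\item If the model is compatible and $\omega$ is a K\"ahler form that is standard in the chart near $p$, then $J_\nu$ can be chosen $\omega$-compatible.
\end{enumerate}
\end{proposition}

\begin{proof}
We work in the chart and extend $I_\nu$ by the standard structure on $\C^{n-3}$. Choose a small product $N=D_{4\rho}\times\{|z'|<R\}$, $z'\in\C^{n-1}$, with closure in $U$. We arrange that $C\cap N$ is the part of $\Gamma$ over $D_{4\rho}$ and lies in $\{|z'|<R/2\}$. In case (iii) we also arrange that $\omega$ is the standard form $\omega_0$ on $N$. Throughout, $\nu$ is large.

\step{1} We define the surfaces. Let $\theta(x)$ be a cutoff function that equals $1$ for $|x|\le2\rho$ and $0$ for $|x|\ge3\rho$. Let $\Sigma_\nu$ agree with $\Gamma_\nu$ over $\overline D_\rho$ and with $C$ outside $N$. Over $\rho\le|x|<4\rho$ let it be the image of $\Gamma$ under $z\mapsto z+\theta(x)(0,e_\nu(z))$.

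This is an embedded surface. It is connected, because every component of $C$ passes through $p$. It is homologous to $C$, because $N$ is contractible. By (M3) it converges to $C$.

Topologically, $\Sigma_\nu$ arises from the normalization of $C$ by removing $\ell$ disks and attaching a connected surface of genus $h$ with $\ell$ boundary circles. In the notation of (\ref{eq:pa}), its genus is
\[
\sum_ig_i-e+\ell+h=p_a(C)+\Delta .
\]

\step{2} We define the almost complex structures. Cut off $I_\nu$ by a fixed function that has compact support in $N\cap\{|x|<3\rho\}$ and equals $1$ near $\Gamma\cap\{|x|\le2\rho\}$. This gives structures $J_\nu'\to J_0$ on $\CP^n$. The surface $\Sigma_\nu$ is $J'_\nu$-holomorphic except possibly in $N\cap\{2\rho\le|x|\le3\rho\}$. We correct $J_\nu'$ there by a pointwise construction.

Let $J$ be a linear complex structure near $J_0$ and let $E$ be a real plane near a $J_0$-complex line. Put $\omega_J=\frac12(\omega_0+\omega_0(J\cdot,J\cdot))$. Let $\Pi$ be the involution that is $+1$ on $E$ and $-1$ on its $\omega_J$-orthogonal complement. Define
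\[
H=\tfrac12(J+\Pi J\Pi),\qquad \mathcal R(J,E)=H(-H^2)^{-1/2}.
\]
The square root is given by its power series, as $-H^2$ is close to the identity. Then $\mathcal R(J,E)$ is a complex structure that depends smoothly on $(J,E)$ and has the following three properties.
\begin{itemize}
\item It commutes with $\Pi$, and so it preserves $E$.
\item If $JE=E$, then $J$ commutes with $\Pi$, and so $\mathcal R(J,E)=J$.
\item If $J$ is $\omega_0$-compatible, then so is $\mathcal R(J,E)$. Indeed, $\Pi$ is then symplectic, $\omega_0(\cdot,H\cdot)$ is an inner product, and $\mathcal R(J,E)$ is obtained from it by polar decomposition.
\end{itemize}

Let $V\subset N\cap\{\rho<|x|<4\rho\}$ be a small neighborhood of the compact set $\Gamma\cap\{2\rho\le|x|\le3\rho\}$. Extend $T\Gamma$ to a smooth field $E$ of $J_0$-complex lines near $\overline V$. Near $\overline V$, the surface $\Sigma_\nu$ is the image of $\Gamma$ under ambient diffeomorphisms that tend to the identity in $C^\infty$. Pushing $E$ forward by them gives plane fields $E_\nu\to E$ on $V$ with $E_\nu=T\Sigma_\nu$ along $\Sigma_\nu$.

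Take a fixed cutoff function with compact support in $V$ that equals $1$ near $\Gamma\cap\{2\rho\le|x|\le3\rho\}$. Use it to interpolate from $J_\nu'$ to $\mathcal R(J'_\nu,E_\nu)$, and call the result $J_\nu$. Since $\mathcal R(J_0,E)=J_0$, we have $J_\nu\to J_0$ in $C^\infty$. Where the cutoff equals $1$, the tangent planes of $\Sigma_\nu$ are $J_\nu$-invariant by the first property. At all other points of $\Sigma_\nu$ they were already $J_\nu'$-invariant, and there $J_\nu=J'_\nu$ by the second. The third property gives (iii).
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{thm:loss}]
Let $g\ge4$. Take the model of Proposition \ref{prop:four}; its excess is $\Delta=6-\delta(\Gamma,0)\ge1$. Lemma \ref{lem:real} with $(g_1,g_2,g_3)=(g-4,0,0)$ gives a curve $C\subset\CP^3\subset\CP^n$. By (\ref{eq:pa}),
\[
p_a(C)=(g-4)-2+\delta(\Gamma,0)=g-\Delta<g .
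\]
Proposition \ref{prop:glue}, applied in the chart $(\Psi\times\id)^{-1}$, provides $J_\nu$ and curves $\Sigma_\nu$ of genus $g$.

If $g\ge6$, use instead the model of Proposition \ref{prop:kahler} and $g_1=g-6$, so that $p_a(C)=g-1$. Since $\Psi(z)=z+O(|z|^2)$, the Fubini--Study form has a potential $|z|^2+\phi(z)$ in our chart, with $\phi$ smooth and $\phi=O(|z|^3)$. Replace $\phi$ by $(1-\chi(z/\eta))\phi$, where $\chi$ is a compactly supported cutoff function equal to $1$ near $0$. This changes the form by $O(\eta)$ in $C^0$. For small $\eta$ we obtain a K\"ahler form $\omega$ that is standard near $p$, and Proposition \ref{prop:glue}\,(iii) applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:prop}]
Take the model of Proposition \ref{prop:large} and apply Lemma \ref{lem:real} with $g_1=0$. Then $p_a(C)=\delta(\Gamma,0)\le7k^2-2k$, and Proposition \ref{prop:glue} gives curves of genus $8k^2-2k$.
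\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:fixed}]
Let $C\subset\CP^3$, $p$, $J_\nu=J(B_\nu)$ and $\Sigma_\nu$ be as in the proof of Theorem \ref{thm:loss}, using the compatible model if $g\ge6$. Fix a large integer $j_0$.

Proof of (i): Choose projective transformations $T_j\to\id$, $j\ge j_0$, such that $p_j=T_jp$ lies neither on $C$ nor on $T_iC$ for $i\ne j$. This can be done inductively, since each stage excludes only finitely many proper analytic subsets of the group. The set $C\cup\bigcup_{i\ne j}T_iC$ is closed, and $p_j\to p$. Hence there are pairwise disjoint balls $U_j$ around $p_j$, with radii tending to zero, such that $U_j$ misses this set.

Apply Proposition \ref{prop:glue} to $T_jC$ and $U_j$. We obtain a tensor $B_j'$ that vanishes outside $U_j$ and satisfies $\|B'_j\|_{C^j}\le2^{-j}$, and an embedded $J(B_j')$-holomorphic curve $\Sigma_j'$ of genus $g$ that equals $T_jC$ outside $U_j$. The series $B=\sum_jB_j'$ converges in $C^\infty$. Its sum vanishes to infinite order along $C$, and it is as small as we like if $j_0$ is large. The curve $\Sigma'_j$ misses $U_i$ for $i\ne j$, so it is $J(B)$-holomorphic. These curves converge to $C$.

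Proof of (ii): Choose points $z_j\to0$ in $\C\setminus\{0\}\subset\CP^1$, and cutoff functions $\theta_j$ on $\CP^1$ with $\theta_j(z_j)=1$ whose supports are pairwise disjoint and miss $0$. Choose $\nu_j\to\infty$ so fast that $\theta_jB_{\nu_j}$ has $C^j$-norm at most $2^{-j}$ on $\CP^3\times\CP^1$. Then
\[
J=J\Bigl(\sum_{j\ge j_0}\theta_jB_{\nu_j}\Bigr)\oplus i
\]
is a smooth almost complex structure, tamed by a product K\"ahler form. It restricts to $J_0$ on $\CP^3\times\{0\}$ and to $J_{\nu_j}$ on $\CP^3\times\{z_j\}$. So the curves $\Sigma_{\nu_j}\times\{z_j\}$ are $J$-holomorphic, and they converge to $C\times\{0\}$. If $g\ge6$, all $B_\nu$ are symmetric, and $J$ is compatible with the sum of $\omega$ and an area form on $\CP^1$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:RT}]
Suppose that such spaces exist. Take $X=\CP^3\times\CP^1$, $J$ and $C$ from Theorem \ref{thm:fixed}\,(ii), and let $A=[C\times\{0\}]$. With $k$ marked points chosen arbitrarily, the curves of that theorem lie in $\M_{g,k}(A;J)$. By (Compactness), the images of the elements of $\Mbar{}^0_{g,k}(A;J)$ form a compact set for the Hausdorff distance. Some element therefore has image $C\times\{0\}$. The map $H_2(\CP^3)\to H_2(X)$ is injective, so by (Naturality) this element belongs to the space $\Mbar{}^0_{g,k}([C];J_0)$ of $\CP^3$. Since $p_a(C)<g$, this contradicts (Genus). For $g\ge6$ both manifolds in this argument are almost K\"ahler.
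\end{proof}

\end{document}
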